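# ENTROPY AND EFFECTIVE CONNECTEDNESS FOR COMPLETE INTERSECTIONS

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification.* Primary 13C40, 14M10; Secondary 13P10, 14H50, 05C12.

## 1. Introduction

In what follows $K$ is an algebraically closed field of any characteristic, and $\log$ is the natural logarithm. A "complete intersection" is a ring $R=K[x_1,\dots,x_n]/(f_1,\dots,f_c)$, where $c\ge1$ and the $f_i$ are a regular sequence of forms of degrees $2\le d_1\le\dots\le d_c$. We put
$$e=\prod d_i,\qquad r=\sum (d_i-1),\qquad \gamma=\frac{\log d_1}{d_1-1}.$$
Thus $e$ is the multiplicity of $R$ and $r$ is its regularity. One has $\log e\le\gamma r$, with equality when the degrees are equal.

In their generalization of Faltings' connectedness theorem [Fal], Hochster and Huneke [HH] attach a graph $\Gamma_R$ to an equidimensional ring. Its vertices are the minimal primes, and $P$ is joined to $Q$ when $P+Q$ has height one. They determine exactly when this graph is connected. For complete intersections, connectedness goes back to Hartshorne [Ha]. These theorems give no information on the length of a path joining two minimal primes, and the obvious bound $e-1$ is exponential in $c$. Our aim is to make connectedness effective. We prove the following (see (3.2)–(3.5)).

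a) If $R$ is a reduced complete intersection, then $\operatorname{diam}\Gamma_R\le 2\sqrt{\gamma r\log e}$. For equal degrees this says that
$$\operatorname{diam}\Gamma_R\le 2\log e .$$

b) In particular, a reduced complete intersection of $c$ quadrics has $\operatorname{diam}\Gamma_R<1.39\,c$. The value $c$ occurs.

c) Every complete intersection curve, reduced or not, satisfies an isoperimetric inequality, which is sharp for equal degrees.

d) A smooth connected curve of degree $\delta$ and genus $g$ that is cut out, as a scheme, by forms of degree $d\ge2$ satisfies the sharp bound $2g-2\le \delta\,((d-1)\log_d\delta-2)$.

Bounding $\operatorname{diam}\Gamma_R$ is the algebraic form of the Hirsch problem, since the graph of a simple polytope is $\Gamma_R$ for a Gorenstein Stanley–Reisner ring (see [Ho]). For polytopes there is a quasi-polynomial bound [KK], and OpenAI has recently reported that there is no polynomial one (see [CW, §1]). Benedetti and Varbaro [BV] conjectured that the diameter is at most the codimension for Cohen–Macaulay rings defined by quadrics. This holds for Stanley–Reisner rings by [AB], and further special cases are treated in [BV] and [DV]. As far as we know, the general bounds available for complete intersections of quadrics were exponential in $c$. Statement b) proves the conjectured bound for reduced complete intersections up to the factor $2\log 2$. We do not obtain the constant $1$.

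In §2 we thicken the components of a curve by unequal amounts, compare the genus of the result with a hyperplane section, and pass to a limit. In §3 this yields an inequality of logarithmic Sobolev type, from which all the results follow. The use of a hyperplane section is Castelnuovo's. Limits of initial ideals come from [Ok] and [Mu], and were computed for powers of a complete intersection in [Ma]. Logarithmic Sobolev inequalities on the cube are due to Gross [Gr]. Estimating entropy one coordinate at a time, and Herbst's argument in (3.2), are standard in probability [BLM].

## 2. Thickenings and their initial ideals

In this section $S=K[x_1,\dots,x_c,y,z]$, and $Y\subseteq\mathbb P^{c+1}$ is the curve defined by $f_1,\dots,f_c$. It need not be reduced. We write $\mathcal O$ for the structure sheaf of $\mathbb P^{c+1}$ and $\mathcal A$ for the ideal sheaf of $Y$, with $\mathcal A^m=\mathcal O$ for $m\le0$. For $\alpha\in\mathbb N^c$ let $|\alpha|=\sum\alpha_i$ and $\alpha\cdot d=\sum\alpha_id_i$. Let $\sigma=\sum d_i$, and let $u_1,\dots,u_c$ be the standard basis of $\mathbb R^c$.

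**(2.1) Definition.** Let $A$ be a set of irreducible components of $Y$. We denote by $\mathcal A_A^{(m)}$ the ideal sheaf of functions that lie in $\mathcal A^m$ at the generic point of every member of $A$. The subscheme defined by $\mathcal A_A^{(1)}$ is also written $A$, and is called a *part* of $Y$. For parts $A$, $B$ without common components, put
$$\mu(B,A)=\sum_{p\in A\cap B}\min\bigl\{\operatorname{length}(\mathcal O_{B,p}/g\mathcal O_{B,p}) : g\in(\mathcal A_A^{(1)})_p\bigr\}.$$
This is finite, by prime avoidance. If $Y$ is nodal, it is the number of points of $A\cap B$.

A *layering* of $Y$ is a partition of its components into nonempty parts $Y_0,\dots,Y_D$ such that $Y_s\cap Y_t=\emptyset$ whenever $|s-t|\ge2$. We then write
$$e_t=\deg Y_t,\qquad \mu_t^+=\mu(Y_t,Y_{t+1}),\qquad \mu_t^-=\mu(Y_t,Y_{t-1}),$$
with $\mu_0^-=\mu_D^+=0$. Note that $\sum e_t=e$.

**(2.2) Remark.** We shall use the following standard facts.

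a) One has $\mathcal A^j/\mathcal A^{j+1}\cong\mathcal O_Y\otimes E_j$, where $E_j=\bigoplus_{|\alpha|=j}\mathcal O(-\alpha\cdot d)$. We write $N_j$ for the rank of $E_j$.

b) Consequently $\mathcal O/\mathcal A^m$ has no embedded points. If $A$ and $B$ are complementary parts, then $\mathcal A^m=\mathcal A_A^{(m)}\cap\mathcal A_B^{(m)}$. The sheaf $\mathcal A_A^{(m)}$ agrees with $\mathcal A^m$ away from $B$, and with $\mathcal O$ away from $A$.

c) The associated points of $\mathcal O/\mathcal A_A^{(m)}$ are generic points of $A$, and its degree is $\deg A\cdot\#\{\alpha:|\alpha|<m\}$.

d) One has $\chi(\mathcal O_A(-n))=\chi(\mathcal O_A)-n\deg A$. We fix a constant $\kappa$ such that $\chi(\mathcal O_A)\le(1+\kappa)\deg A$ for every part $A$.

The next proposition is the only place in this section where $Y$ must be reduced.

**(2.3) Proposition.** *If $Y$ is reduced, then every layering satisfies $\mu_t^++\mu_t^-\le re_t$ for all $t$.*

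*Proof.* Choose general coordinates. Then $R=S/(f_1,\dots,f_c)$ is module-finite over $T=K[y,z]$. Since $Y$ is generically smooth, $\operatorname{Jac}=\det(\partial f_i/\partial x_j)$ vanishes identically on no component. Write
$$f_i(x,y,z)-f_i(x',y,z)=\sum_j q_{ij}\,(x_j-x_j'),$$
where $q_{ij}$ is a form of degree $d_i-1$, and let $\Delta=\det(q_{ij})$. Let $R_t$ be the homogeneous coordinate ring of $Y_t$. Since $T$ is normal there is a trace map $R_t\to T$, and it preserves degrees. View $\Delta$ in $R\otimes_TR_t$ and apply the trace to the second factor. This gives a form $g\in R$ of degree $r$.

The fiber of $\operatorname{Spec}R$ over a general point of $\operatorname{Spec}T$ is reduced. For $p$ in this fiber, $g(p)=\sum\Delta(p,p')$, where $p'$ runs over the points of the fiber lying on the cone over $Y_t$. If $p\ne p'$, the matrix $(q_{ij}(p,p'))$ kills $p-p'$, so that $\Delta(p,p')=0$. Also, $\Delta(p,p)=\operatorname{Jac}(p)$. Hence $g$ vanishes on all the other layers, and on no component of $Y_t$.

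By Bézout's theorem, $g$ cuts out on $Y_t$ a scheme of length $re_t$. The result follows, because $Y_t\cap Y_{t-1}$ and $Y_t\cap Y_{t+1}$ are disjoint. ∎

We next estimate the effect of thickening one part more than its complement. The error can be measured on either of the two.

**(2.4) Proposition.** *Let $A$, $B$ be complementary parts, let $0\le b\le a$, and let $\mathcal F=\mathcal A^b/(\mathcal A^b\cap\mathcal A_A^{(a)})$. Then*
$$\chi(\mathcal F)\le\sum_{j=b}^{a-1}\chi(\mathcal O_A\otimes E_j)+\min\Bigl\{\mu(B,A)\sum_{j=b}^{a-1}(a-j)N_j,\ \ \mu(A,B)\sum_{j=b}^{a-1}(j-b)N_j\Bigr\}.$$

*Proof.* The kernel of the surjection $\mathcal A^b/\mathcal A^a\to\mathcal F$ has a filtration with factors $\mathcal K_j$, $b\le j<a$, where $\mathcal K_j$ is the image of $\mathcal A^j\cap\mathcal A_A^{(a)}$ in $\mathcal O_Y\otimes E_j$. Sections of $\mathcal K_j$ vanish at the generic points of $A$. As $Y$ has no embedded points, the map $\mathcal K_j\to\mathcal O_B\otimes E_j$ is injective. It is bijective away from $A\cap B$.

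If $p\in A\cap B$ and $g\in(\mathcal A_A^{(1)})_p$, then $g^{a-j}\mathcal A^j_p\subseteq(\mathcal A_A^{(a)})_p$, so that $g^{a-j}$ kills the cokernel at $p$. Therefore
$$\chi(\mathcal K_j)\ge\chi(\mathcal O_B\otimes E_j)-(a-j)N_j\,\mu(B,A).$$
The kernel of $\mathcal O_Y\to\mathcal O_B$ embeds in $\mathcal O_A$ with finite colength, and so
$$\chi(\mathcal O_Y\otimes E_j)-\chi(\mathcal O_B\otimes E_j)\le\chi(\mathcal O_A\otimes E_j).$$
Summing over $j$ gives the first bound.

For the second, filter $\mathcal F$ with factors
$$\mathcal F_j=(\mathcal A^b\cap\mathcal A_A^{(j)})/(\mathcal A^b\cap\mathcal A_A^{(j+1)}),\qquad b\le j<a.$$
The kernel of $\mathcal A^j/\mathcal A^{j+1}\to\mathcal F_j$ consists of the sections vanishing at the generic points of $A$. Its image $\mathcal G_j$ is therefore isomorphic to $\mathcal O_A\otimes E_j$, and $\mathcal G_j=\mathcal F_j$ away from $A\cap B$.

Let $p\in A\cap B$, and let $h\in(\mathcal A_B^{(1)})_p$ attain the minimum in the definition of $\mu(A,B)$. We work with stalks at $p$. By (2.2c), $h$ is a nonzerodivisor on $\mathcal F_j$. Moreover,
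$$h^{j-b}(\mathcal A^b\cap\mathcal A_A^{(j)})\subseteq\mathcal A_B^{(j)}\cap\mathcal A_A^{(j)}=\mathcal A^j .$$
Thus multiplication by $h^{j-b}$ embeds $\mathcal F_j/\mathcal G_j$ in $\mathcal G_j/h^{j-b}\mathcal G_j$. It follows that
$$\chi(\mathcal F_j)\le\chi(\mathcal O_A\otimes E_j)+(j-b)N_j\,\mu(A,B),$$
and we sum over $j$ again. ∎

**(2.5) Discussion.** Fix a layering for the rest of this section. Choose the coordinates generally, so that $f_1,\dots,f_i,x_{i+1},\dots,x_c,y,z$ is a system of parameters for each $i$, and so that the hyperplane $H=\{z=0\}$ contains no point lying on two layers. Then $Y\cap H$ is a zero-dimensional complete intersection that misses $\{y=0\}$. Its portion on $Y_t$ has length $e_t$.

For $m=(m_0,\dots,m_D)\in\mathbb Z^{D+1}$, let $I'(m)\subseteq K[x,y]$ be the ideal generated by the forms that lie in $\mathcal A^{m_t}\mathcal O_H$ at each point of $Y_t\cap H$, for all $t$. Let $J(m)\subseteq K[x]$ be its image modulo $y$. We use the reverse lexicographic order with $x_1>\dots>x_c$, and set
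$$\Sigma(m)=\{a\in\mathbb N^c: x^a\notin\operatorname{in}J(m)\}.$$
Since $y$ is a nonzerodivisor modulo $I'(m)$, we have
$$\dim_K\bigl(K[x,y]/I'(m)\bigr)_n=\#\{a\in\Sigma(m):|a|\le n\}. \tag{1}$$
For large $n$ this is the length of the scheme defined by $I'(m)$, whence
$$\#\Sigma(m)=\sum_te_t\,\#\{\alpha:|\alpha|<m_t\}. \tag{2}$$

**(2.6) Proposition.** *Suppose that $m_0\le\dots\le m_D$, and let $\sum^{(t)}$ denote a sum over the $\alpha\in\mathbb N^c$ with $m_t\le|\alpha|<m_{t+1}$. Then*
$$\sum_{a\in\Sigma(m)}|a|\ \ge\ \sum_te_t\sum_{|\alpha|<m_t}(\alpha\cdot d-\kappa)\ -\ \sum_{t<D}\ell_t,$$
*where*
$$\ell_t=\min\Bigl\{\mu_t^+\,{\textstyle\sum^{(t)}}(m_{t+1}-|\alpha|),\ \ \mu_{t+1}^-\,{\textstyle\sum^{(t)}}(|\alpha|-m_t)\Bigr\}.$$

*Proof.* Replacing the negative $m_t$ by $0$ does not increase any $\ell_t$ and changes nothing else. So we may assume that $m_0\ge0$. Let
$$\mathcal I_t=\bigcap_s\mathcal A_{Y_s}^{(\min(m_s,m_t))},\qquad\text{so that}\qquad \mathcal A^{m_0}=\mathcal I_0\supseteq\dots\supseteq\mathcal I_D.$$

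Fix $t<D$. Let $A$ be the part formed by the layers with index greater than $t$, and let $B$ be its complement. Then $\mathcal I_{t+1}=\mathcal I_t\cap\mathcal A_A^{(m_{t+1})}$, so that $\mathcal I_t/\mathcal I_{t+1}$ is supported on $A$. By the definition of a layering, the complement of $Y_0\cup\dots\cup Y_{t-1}$ is a neighborhood of $A$, and on it $\mathcal I_t=\mathcal A^{m_t}$. Hence $\mathcal I_t/\mathcal I_{t+1}$ is the sheaf $\mathcal F$ of (2.4), with $b=m_t$ and $a=m_{t+1}$. Only $Y_t$ and $Y_{t+1}$ pass through the points of $A\cap B$, so that $\mu(B,A)=\mu_t^+$ and $\mu(A,B)=\mu_{t+1}^-$.

Add the estimates from (2.4), and use (2.2a) for $\mathcal O/\mathcal I_0$. By (2.2d) we obtain
$$\chi(\mathcal O/\mathcal I_D)\le\sum_te_t\sum_{|\alpha|<m_t}(1+\kappa-\alpha\cdot d)+\sum_{t<D}\ell_t. \tag{3}$$

Now let $I\subseteq S$ be the saturated ideal of $\mathcal I_D$. Then $z$ is a nonzerodivisor on $S/I$, and the image of $I$ in $K[x,y]$ lies in $I'(m)$. By (1), for large $n$,
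$$\dim_K(S/I)_n\ \ge\ \sum_{i\le n}\dim_K\bigl(K[x,y]/I'(m)\bigr)_i=\sum_{a\in\Sigma(m)}(n+1-|a|).$$
By (2.2c) and (2), the left side equals $n\cdot\#\Sigma(m)+\chi(\mathcal O/\mathcal I_D)$. Thus $\chi(\mathcal O/\mathcal I_D)\ge\sum_{a\in\Sigma(m)}(1-|a|)$. Comparing with (3), and using (2) once more, we get the result. ∎

We now let the thickenings grow. Fix integers $k_0\le\dots\le k_D$, and let $\Phi(x)=\exp(x)-1-x$. For $\lambda>0$ put $\lambda_t=\lambda(k_{t+1}-k_t)$ and
$$W(\lambda)=\sum_te_t\exp(\lambda k_t),$$
$$L(\lambda)=\sum_{t<D}\min\bigl\{\mu_t^+\exp(\lambda k_t)\,\Phi(\lambda_t),\ \ \mu_{t+1}^-\exp(\lambda k_{t+1})\,\Phi(-\lambda_t)\bigr\}.$$

**(2.7) Proposition.** *There is a function $\nu:\mathbb R_{\ge0}^c\to\mathbb R$ with the following properties.*

a) *For all $a\in\mathbb R^c_{\ge0}$, all $i$, and all $x\ge0$, one has $x/d_i\le\nu(a+xu_i)-\nu(a)\le x$.*

b) *For all $\lambda>0$, one has $\lambda^c\int\exp(-\lambda\nu(a))\,da=W(\lambda)$.*

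c) *For all $\lambda>0$, one has $\lambda^{c+1}\int|a|\exp(-\lambda\nu(a))\,da\ge\sigma W(\lambda)-L(\lambda)$.*

*Proof.* For $M\in\mathbb Z$ and $N\in\mathbb N$, write $M+Nk$ for the vector with entries $M+Nk_t$. For $a\in\mathbb N^c$ define
$$\nu_N(a)=\max\{M\in\mathbb Z:x^a\in\operatorname{in}J(M+Nk)\}.$$
The ideals $J(M+Nk)$ decrease as $M$ increases. They are the unit ideal for $M\le-Nk_D$, and they contain no nonzero form of degree less than $M+Nk_D$. Thus the maximum exists, and
$$-Nk_D\le\nu_N(a)\le|a|-Nk_D .$$
The function $\nu_N$ is nondecreasing in each coordinate, and $a\in\Sigma(M+Nk)$ if and only if $\nu_N(a)<M$.

We need three further properties. First, $J(m)J(m')\subseteq J(m+m')$, so that
$$\nu_{N+N'}(a+a')\ge\nu_N(a)+\nu_{N'}(a'). \tag{4}$$

Second, for $j\in\mathbb N$,
$$\nu_0(ju_i)\ge (j-r)/d_i. \tag{5}$$
To see this, set $x_{i+1},\dots,x_c,y,z$ equal to zero. Then $K[x_1,\dots,x_i]$ is free over the subring generated by the images of $f_1,\dots,f_i$, with a basis in degrees at most $r$. These images have degrees at most $d_i$. Hence $x_i^j$ lies in the $n$th power of the ideal they generate, for some $n\ge(j-r)/d_i$. It follows that $J(n,\dots,n)$ contains a form congruent to $x_i^j$ modulo $(x_{i+1},\dots,x_c)$. The initial monomial of this form is $x_i^j$.

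Third,
$$\nu_N(a)\le\nu_N(a-a_iu_i)+a_i. \tag{6}$$
Indeed, let $\partial$ be the Hasse derivative of order $a_i$ with respect to $x_i$, so that $\partial x^b=\binom{b_i}{a_i}x^{b-a_iu_i}$. By the Leibniz rule on the chart $y=1$, it maps $I'(M+Nk)$ into $I'(M-a_i+Nk)$. It commutes with setting $y=0$. It also takes a form with initial monomial $x^a$ to one with initial monomial $x^{a-a_iu_i}$, in every characteristic, since $\binom{a_i}{a_i}=1$.

For $a\in\mathbb R_{\ge0}^c$, the sequence $\nu_N(\lfloor Na\rfloor)$ is superadditive by (4), and it is $O(N)$. We may therefore define
$$\nu(a)=\lim_{N\to\infty}\nu_N(\lfloor Na\rfloor)/N .$$
The lower bound in a) follows from (4) and (5). For the upper bound, suppose that $a_i=0$ and let $\phi(x)=\nu(a+xu_i)$. The function $\phi$ is nondecreasing, and it is midpoint concave by (4). Hence it is concave. By (6), $\phi(x)\le\phi(0)+x$ for all $x\ge 0$. All the slopes of $\phi$ are therefore at most $1$, which proves a).

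Now let $q=\exp(-\lambda/N)$, and note that $\sum_{M>n}(1-q)q^{M-1}=q^n$. Take $m=M+Nk$ in (2), multiply by $(1-q)q^{M-1}$, and sum over $M\in\mathbb Z$. Since $\sum_\alpha q^{|\alpha|}=(1-q)^{-c}$, we get
$$(1-q)^c\sum_aq^{\nu_N(a)}=W(\lambda). \tag{7}$$

Treat (2.6) in the same way. We use that $\sum_\alpha(\alpha\cdot d)q^{|\alpha|}=\sigma q(1-q)^{-c-1}$, and that a sum of minima is at most the minimum of the sums. In the term $\ell_t$ we substitute $i=m_{t+1}-|\alpha|$, which runs from $1$ to $n_t=N(k_{t+1}-k_t)$. The result is
$$
\begin{aligned}
(1-q)^{c+1}\sum_a|a|\,q^{\nu_N(a)}\ \ge\ &\bigl(\sigma q-\kappa(1-q)\bigr)W(\lambda)\\
&-\sum_{t<D}\exp(\lambda k_{t+1})(1-q)^2\min\Bigl\{\mu_t^+\sum_{i=1}^{n_t}i\,q^{i-1},\ \mu_{t+1}^-\sum_{i=1}^{n_t}(n_t-i)q^{i-1}\Bigr\}.
\end{aligned}\tag{8}
$$

Let $N\to\infty$. Then $N(1-q)\to\lambda$, and
$$(1-q)^2\sum_{i=1}^{n_t}i\,q^{i-1}\longrightarrow\int_0^{\lambda_t}x\exp(-x)\,dx=\exp(-\lambda_t)\Phi(\lambda_t),$$
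$$(1-q)^2\sum_{i=1}^{n_t}(n_t-i)q^{i-1}\longrightarrow\int_0^{\lambda_t}(\lambda_t-x)\exp(-x)\,dx=\Phi(-\lambda_t).$$
So the right side of (8) tends to $\sigma W(\lambda)-L(\lambda)$.

Finally, $N^{-c}\sum_aq^{\nu_N(a)}=\int\exp(-\lambda\nu_N(\lfloor Na\rfloor)/N)\,da$, and there is a similar formula with the factor $|a|$. By (4) and (5), $\nu_N(a)\ge-Nk_D+\sum_i(a_i-r)/d_i$, so that dominated convergence applies. The left sides of (7) and (8) thus tend to those of b) and c). ∎

The last ingredient is analytic. Its one-variable case rests on the classical expression of entropy in terms of the hazard rate.

**(2.8) Proposition.** *Let $V:\mathbb R_{\ge0}^c\to\mathbb R$ satisfy the inequalities in (2.7a). Let $Z=\int\exp(-V)$, and let $\mathbf E$ denote expectation for the probability density $p=\exp(-V)/Z$. Then*
$$\log Z+\mathbf E V\ \ge\ c+\log e-\gamma\,(\sigma-\mathbf E|a|).$$

*Proof.* The left side is the entropy $h=-\int p\log p$. First consider one variable, with the slopes of $V$ between $1/d$ and $1$, where $d\ge d_1$. Put $F(x)=\int_x^\infty p$ and
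$$\rho(x)=\frac{F(x)}{p(x)}=\int_0^\infty\exp\bigl(V(x)-V(x+s)\bigr)\,ds .$$
Then $1\le\rho\le d$, and $\mathbf E\rho=\int F=\mathbf Ex$. Since $-\int p\log F=-\int_0^1\log u\,du=1$, we have $h=1+\mathbf E\log\rho$. On $[1,d]$ the logarithm lies above its chord, so that
$$\log\rho\ \ge\ \log d-\frac{\log d}{d-1}(d-\rho)\ \ge\ \log d-\gamma(d-\rho).$$
Thus $h\ge1+\log d-\gamma(d-\mathbf Ex)$.

In general, the chain rule for entropy and the fact that conditioning does not increase entropy [CT, §8.6] give
$$h\ \ge\ \sum_i h(a_i\mid a_j,\ j\ne i).$$
All the entropies involved are finite, because $p$ lies between two decaying exponentials. Each conditional density of $a_i$ is of the kind just treated, with $d=d_i$. Averaging the one-variable bound and summing over $i$ proves the proposition. ∎

## 3. Effective connectedness theorems

We begin with the inequality from which everything else will be deduced.

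**(3.1) Theorem.** *Let $Y_0,\dots,Y_D$ be a layering of a complete intersection curve, and let $k_0\le\dots\le k_D$ be integers. Define $W$ and $L$ as before (2.7), and put $G(\lambda)=\log(W(\lambda)/e)$. Then, for all $\lambda>0$,*
$$\lambda G'(\lambda)-G(\lambda)\ \le\ \gamma\,\frac{L(\lambda)}{W(\lambda)} .$$

*Proof.* Apply (2.8) to $V(a)=\lambda\nu(a/\lambda)$, which satisfies the same slope conditions as $\nu$. By (2.7b), $Z=W(\lambda)$. Logarithmic differentiation of (2.7b) with respect to $\lambda$ gives $\mathbf EV=c-\lambda G'(\lambda)$. By (2.7c), $\sigma-\mathbf E|a|\le L(\lambda)/W(\lambda)$. Hence
$$\log W(\lambda)+c-\lambda G'(\lambda)\ \ge\ c+\log e-\gamma L(\lambda)/W(\lambda),$$
as required. ∎

We can now prove the main result. If $R$ is a reduced complete intersection, we give each minimal prime $P$ the weight $e(R/P)/e$, where $e(R/P)$ is the multiplicity of $R/P$. This is a probability measure on the vertices of $\Gamma_R$.

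**(3.2) Theorem.** *Let $R$ be a reduced complete intersection of dimension at least two.*

a) *Let $\varphi$ be an integer-valued function on the vertices of $\Gamma_R$ that changes by at most one along each edge, and let $\bar\varphi$ be its mean. For every $s>0$, the vertices with $\varphi\ge\bar\varphi+s$ have total weight at most $\exp\bigl(-s^2/(\gamma r)\bigr)$.*

b) *One has $\operatorname{diam}\Gamma_R\le2\sqrt{\gamma r\log e}$.*

*Proof.* a) The graph is connected (see [Ha], or [HH, (3.6) and (3.13)]). We may therefore assume that the values of $\varphi$ are exactly $0,\dots,D$. Let $X_t$ be the union of the components of $X=\operatorname{Proj}R$ on which $\varphi=t$. If $|t-t'|\ge2$, then $X_t\cap X_{t'}$ has codimension at least two in $X$.

Intersect $X$ with a general linear space of dimension $c+1$. By Bertini's theorem we obtain a reduced complete intersection curve $Y$ with the same degrees $d_i$. The sections $Y_t$ of the $X_t$ form a layering, and $e_t=\deg X_t$.

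Apply (3.1) with $k_t=t$. Bound each minimum in $L(\lambda)$ by the average of its two entries, with weights proportional to $\Phi(-\lambda)$ and $\Phi(\lambda)$, respectively. Using (2.3), we find that
$$L(\lambda)\le w(\lambda)\sum_t(\mu_t^++\mu_t^-)\exp(\lambda t)\le r\,w(\lambda)W(\lambda),\qquad\text{where}\quad\frac1{w(\lambda)}=\frac1{\Phi(\lambda)}+\frac1{\Phi(-\lambda)} .$$

We claim that $w(\lambda)\le\lambda^2/4$. The function $x^2/2-(1-x/3)\Phi(x)$ vanishes at $0$ together with its derivative. Its second derivative is $(1-(1-x)\exp(x))/3\ge0$. Hence the function is nonnegative, so that $x^2/(2\Phi(x))\ge1-x/3$ for $x\ne0$. Adding the cases $x=\lambda$ and $x=-\lambda$ proves the claim.

Theorem 3.1 now says that $(G(\lambda)/\lambda)'\le\gamma r/4$. Since $G(\lambda)/\lambda\to\bar\varphi$ as $\lambda\to0$, integration gives
$$G(\lambda)\le\lambda\bar\varphi+\gamma r\lambda^2/4 .$$
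By Markov's inequality, the weight in question is at most $\exp(-\lambda s+\gamma r\lambda^2/4)$. Take $\lambda=2s/(\gamma r)$.

b) Let $\varphi$ be the distance from a fixed vertex. Every vertex has weight at least $1/e$, so a) gives $\max\varphi-\bar\varphi\le\sqrt{\gamma r\log e}$. Applied to $-\varphi$, it gives $\bar\varphi\le\sqrt{\gamma r\log e}$. Add the two inequalities. ∎

**(3.3) Corollary.** *Let $R$ be a reduced complete intersection of codimension $c$.*

a) *If the equations all have degree $d$, then $\operatorname{diam}\Gamma_R\le2\log e=2c\log d$. For quadrics, $\operatorname{diam}\Gamma_R\le(2\log2)\,c<1.39\,c$.*

b) *For arbitrary degrees, $\operatorname{diam}\Gamma_R\le2\gamma r<1.39\,r$. If $d_1\ge4$, then $\operatorname{diam}\Gamma_R<r$.*

*Proof.* In dimension one the graph is complete, so that (3.2b) holds in that case too. Now use that $\log e\le\gamma r$, with equality for equal degrees, that $\gamma\le\log2$, and that $2\gamma<1$ when $d_1\ge4$. ∎

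Taking only two layers in (3.1), we obtain a quantitative form of the statement that complementary parts must meet. Here the curve need not be reduced.

**(3.4) Theorem.** *Let $A$ and $B$ be nonempty complementary parts of a complete intersection curve. Then*
$$\mu(B,A)\ \ge\ \frac1\gamma\,\deg A\cdot\log\frac{e}{\deg A}.$$

*Proof.* Apply (3.1) with $Y_0=B$, $Y_1=A$, $k_0=0$ and $k_1=1$. Then $W(\lambda)=\deg B+\exp(\lambda)\deg A$ and $L(\lambda)\le\mu(B,A)\Phi(\lambda)$. As $\lambda\to\infty$, we have $\lambda G'(\lambda)-G(\lambda)\to\log(e/\deg A)$, while $\Phi(\lambda)/W(\lambda)\to1/\deg A$. ∎

By linkage, this has a consequence for curves that are not themselves complete intersections.

**(3.5) Corollary.** *Let $C\subseteq\mathbb P^{c+1}$ be a smooth connected curve of degree $\delta$ and genus $g$. Suppose that $C$ is cut out as a scheme by forms of degree $d\ge2$. Then*
$$2g-2\ \le\ \delta\,\bigl((d-1)\log_d\delta-2\bigr).$$
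*Equality holds if $C$ is a complete intersection of forms of degree $d$.*

*Proof.* Choose general forms $f_1,\dots,f_c$ of degree $d$ vanishing on $C$. The linear system has no base points away from $C$, so these forms define a curve $Y$. They also give a map $\mathcal O_C(-d)^c\to N_C^*$ to the conormal bundle. The bundle $N_C^*(d)$ is generated by the forms of degree $d$ vanishing on $C$, and square matrices of corank at least two have codimension four. By a dimension count, the map is generically bijective and has corank at most one everywhere. In particular, $C$ is a part of $Y$. The determinant of the map vanishes on a divisor of degree
$$\zeta=cd\delta-\deg N_C=c(d-1)\delta-2\delta-(2g-2).$$

If $Y=C$, then $\zeta=0$ and $\delta=d^c$, which is the asserted equality. Otherwise, let $B$ be the complementary part. Near a point of $C$, some $c-1$ of the $f_i$ define a smooth surface. On this surface $C$ has an equation $u$, and the remaining $f_i$ is $uv$, where $v$ is an equation for $B$. Up to a unit, the determinant is the restriction of $v$ to $C$. Its order at the point is the colength of $(u,v)$, which is the length of $\mathcal O_B/u\mathcal O_B$ there. Hence $\mu(B,C)\le\zeta$, and (3.4) gives
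$$\zeta\ \ge\ (d-1)\,\delta\,(c-\log_d\delta).$$
This is the stated inequality. ∎

**(3.6) Remark.** For $d=2$, Corollary 3.5 reads $g\le\frac12\delta\log_2\delta-\delta+1$. This is the bound that Castelnuovo's method gives whenever the Eisenbud–Green–Harris conjecture on Hilbert functions [EGH] is available. The proof above makes no use of that conjecture, and is valid in all characteristics.

**(3.7) Remarks on sharpness.** Let each $f_i$ be a product of $d$ general linear forms in $c+2$ variables. Then $Y$ is a nodal union of $d^c$ lines, and $\Gamma_R$ is the Cartesian product of $c$ complete graphs on $d$ vertices. Its diameter is $c$. Thus, for each $d$, the linear growth in $c$ in (3.3a) is the best possible.

In the same example, let $A$ consist of the lines on which prescribed factors of $f_1,\dots,f_j$ vanish. Then $\deg A=d^{c-j}$ and $\mu(B,A)=j(d-1)d^{c-j}$, so that equality holds in (3.4). For these particular curves, (3.4) is the logarithmic form of the edge-isoperimetric inequality of Harper [Har] and Lindsey [Li].

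A bound that is logarithmic in the multiplicity cannot extend to Gorenstein rings. The Stanley–Reisner ring of a cycle with $e\ge4$ edges is reduced, Gorenstein, and defined by quadrics. It has multiplicity $e$, and its graph has diameter $\lfloor e/2\rfloor$.

We do not know whether the factor $2\log2$ for quadrics can be replaced by $1$, as the conjecture in [BV] predicts. Nor do we know whether (3.2b) holds when $R$ is not reduced. Theorem 3.1 applies in that case, and what is missing is a substitute for (2.3).
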